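\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{cor}{Corollary}
\newtheorem{prop}[cor]{Proposition}
\newtheorem{con}[cor]{Control}
\newtheorem{thm}[cor]{Theorem}
\numberwithin{cor}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}

\title[Exit Laws in Dimension Two and Optimal Rates]{Exit Laws of Isotropic Diffusions in Random Environment: Dimension Two and Optimal Rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
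This paper concerns diffusions in a stationary, isotropic random environment with a finite range of dependence and weak disorder. Their smoothed exit laws from domains of size $1/\epsilon$ are shown to converge almost surely to harmonic measure in every dimension $d\geq2$. This was known for $d\geq3$, with a small algebraic rate; dimension two is critical. For smooth boundary data the error is of order $\abs{\log\epsilon}^{-1/2}$ if $d=2$ and $\epsilon^{1/2}$ if $d=3$, and both rates are optimal. If $d\geq4$ it is at most $\epsilon^{1-\theta}$ for every $\theta>0$, and the exponent one is optimal. The proof is a self-contained renormalization argument.
\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

This paper determines, in every dimension $d\geq2$, the limit of the exit distributions from large domains of the diffusion generated by
\begin{equation}\label{generator}
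L=\frac12\sum_{i,j=1}^da_{ij}(x,\omega)\frac{\partial^2}{\partial x_i\partial x_j}+\sum_{i=1}^db_i(x,\omega)\frac{\partial}{\partial x_i}.
\end{equation}
The matrix $A=(a_{ij})$ and drift $b=(b_i)$ are those of Sznitman and Zeitouni \cite{SZ}. They are stationary and Lipschitz, they have a finite range of dependence, their law is invariant under the symmetries of the cube, and $\abs{A-I}$ and $\abs{b}$ are bounded by a small constant $\eta_0$. The precise assumptions are collected in (\ref{steady}).

Let $U\subset\R^d$ be a bounded domain with an exterior ball condition, and let $f\in C(\partial U)$. If $\tau^\epsilon$ is the exit time from $U/\epsilon$, then $u^\epsilon(x)=E_{x/\epsilon,\omega}(f(\epsilon X_{\tau^\epsilon}))$ solves
\begin{equation}\label{eq}
\left\{\begin{array}{ll}\frac12\tr(A(\frac x\epsilon,\omega)D^2u^\epsilon)+\frac1\epsilon b(\frac x\epsilon,\omega)\cdot Du^\epsilon=0&\textrm{on}\;\;U,\\ u^\epsilon=f&\textrm{on}\;\;\partial U.\end{array}\right.
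\end{equation}
Its Brownian counterpart is the solution of
\begin{equation}\label{hom}
\left\{\begin{array}{ll}\Delta\overline u=0&\textrm{on}\;\;U,\\ \overline u=f&\textrm{on}\;\;\partial U.\end{array}\right.
\end{equation}
Fehrman \cite{F1} proved that $u^\epsilon\to\overline u$ almost surely when $d\geq3$. The first theorem extends this to the plane.

\begin{thm}\label{main}
Let $d\geq2$ and assume (\ref{steady}), with $\eta_0$ sufficiently small. There is an event of probability one on which, for every bounded domain $U$ with an exterior ball condition and every $f\in C(\partial U)$, the solutions of (\ref{eq}) converge to the solution of (\ref{hom}) uniformly on $\overline U$ as $\epsilon\to0$.
\end{thm}

For $d\geq3$ and data with modulus of continuity $\varpi_f$, the error obtained in \cite{F1} is $C\norm{f}_{L^\infty}\epsilon^{c_0}+C\varpi_f(\epsilon^{c_1})$, with $c_1<1/(4000d)$. To state the rates proven here, let $\theta=\frac12$ if $d\in\{2,3\}$, let $\theta\in(0,\frac12]$ be arbitrary if $d\geq4$, and define for $r\geq1$
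\begin{equation}\label{rho}
\rho(r)=\left\{\begin{array}{ll}(\log(2+r))^{-1/2}&\textrm{if}\;\;d=2,\\ r^{-1/2}&\textrm{if}\;\;d=3,\\ r^{-1+\theta}&\textrm{if}\;\;d\geq4.\end{array}\right.
\end{equation}

\begin{thm}\label{rate}
Let $d\geq2$ and assume (\ref{steady}), with $\eta_0$ sufficiently small independently of $\theta$. Let $U$ be a bounded domain with an exterior ball condition. There are random variables $\mathcal X_\epsilon$, for $0<\epsilon<1$, satisfying
$$\E(\mathcal X_\epsilon^p)^{1/p}\leq C_p\,\rho(1/\epsilon)\;\;\textrm{for every}\;\;p<\infty,$$
such that, whenever $\overline u$ is Lipschitz on $\overline U$, and in particular whenever $f\in C^2(\R^d)$,
\begin{equation}\label{rate_lip}
\norm{u^\epsilon-\overline u}_{L^\infty(U)}\leq\mathcal X_\epsilon\Lip(\overline u).
\end{equation}
If $f$ has a nondecreasing modulus of continuity $\varpi_f$ on $\R^d$, then
\begin{equation}\label{rate_mod}
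\norm{u^\epsilon-\overline u}_{L^\infty(U)}\leq C\varpi_f(\mathcal X_\epsilon^{1/2}).
\end{equation}
Almost surely, for every $\gamma>0$, the bound $\mathcal X_\epsilon\leq\abs{\log\epsilon}^\gamma\rho(1/\epsilon)$ holds for all small $\epsilon$.
\end{thm}

The rate in (\ref{rate_lip}) cannot be improved if $d\in\{2,3\}$, and its exponent cannot be improved if $d\geq4$.

\begin{thm}\label{sharp}
Let $U=B_1$ and $f(x)=x_1$. If $d\in\{2,3\}$, then for every $\eta_0>0$ there is an environment satisfying (\ref{steady}) for which, for some $c>0$ and all small $\epsilon$,
$$\E\big(\norm{u^\epsilon-\overline u}_{L^\infty(U)}^2\big)^{1/2}\geq c\,\rho(1/\epsilon).$$
In any dimension, and for any environment satisfying (\ref{steady}) whose drift does not vanish identically, the left side is at least $c\epsilon$ for small $\epsilon$.
\end{thm}

The proof follows two objects from scale to scale. The first is the error $\delta_r$ with which $L$-harmonic functions can be approximated by harmonic functions on a ball of radius $r$. The maximum principle shows that a single bad ball, whatever the coefficients inside it, changes this error on a scale $K$ times larger by at most $CK^{-1}\log K$. See Proposition \ref{heal}. This replaces the analysis of traps, and it controls high moments of $\delta_r$ by low moments.

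The second object is a small local random kernel $F$ such that mollifications $v$ of $L$-harmonic functions almost solve $-\Delta v=Fv$. The integrated covariance $V$ of the drift of $F$ measures the disorder. To first order, a change of scale by $K$ multiplies $V$ by $K^{2-d}$, which gives the rates for $d\geq3$. In the plane this factor is one, and the outcome is decided at the next order. Proposition \ref{variance} shows that
\begin{equation}\label{intro_flow}
V\longmapsto V-\frac{\log K}{4\pi}V^2+\textrm{smaller terms}.
\end{equation}
The disorder at scale $r$ is therefore at most of order $1/\log r$.

Isotropic weak disorder was first treated rigorously by Bricmont and Kupiainen \cite{BK} for random walks, and in \cite{SZ} for diffusions. Exit laws of random walks from balls were studied by Bolthausen and Zeitouni \cite{BZ} and by Baur and Bolthausen \cite{BB}. Fehrman treated general domains in \cite{F1} and exit times in \cite{F2}, both on the basis of \cite{SZ}. All of these works require $d\geq3$. That two is the critical dimension, and that the correction in (\ref{intro_flow}) is negative, were predicted by formal expansions of Derrida and Luck \cite{DL} and Fisher \cite{Fi}. The planar problem is also discussed in Bolthausen's lectures \cite{Bo}. Rigorous results on critical drifts, such as \cite{CHT,ABK1,ABK2}, concern divergence-free or gradient fields and use that structure. For a general isotropic drift, the case $d=2$ of Theorem \ref{main} appears to be new.

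Several ideas are borrowed. The principle that one bad region is harmless and two are improbable underlies \cite{BK,SZ,BZ}. Harmonic approximation as a source of large-scale Lipschitz bounds goes back to Avellaneda and Lin \cite{AL} and, for random media, to Armstrong and Smart \cite{AS}. The recursion for $F$ is a truncated resolvent expansion in the spirit of \cite{BK} and of Polchinski \cite{Po}. No result of these papers is used in the proofs.

The method concerns the place of exit and not its time, so it does not prove an invariance principle in the plane. It also does not determine the logarithmic corrections to the rate $\epsilon$ when $d\geq4$.

Section \ref{preliminaries} fixes the notation and assumptions, and Section \ref{inductive} states the inductive estimate. That estimate is proven in Sections \ref{section_heal}, \ref{section_kernel} and \ref{section_flow}. Section \ref{section_hit} supplies the hitting estimate needed at the boundary. Theorems \ref{main} and \ref{rate} are proven in Section \ref{section_rate}, and Theorem \ref{sharp} in Section \ref{section_sharp}.

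\section{Preliminaries}\label{preliminaries}

\subsection{Notation}

The open ball of radius $r$ about $x$ is $B_r(x)$, and $B_r=B_r(0)$. The norm of $L^p(\Omega)$ is $\norm{\cdot}_p$. The grid $\G=d^{-1}\mathbb Z^d$ contains a point within distance $\frac12$ of every point of $\R^d$. The fundamental solution of $-\Delta$ is $\Phi$. A smooth radial probability density $\zeta$ supported in $B_{1/100}$ is fixed, and $\zeta_r=r^{-d}\zeta(\cdot/r)$. In products of operators, a function such as $\zeta$ stands for convolution with it. For stationary random fields with compactly supported covariance,
$$\langle X,Y\rangle=\int_{\R^d}\Cov(X(0),Y(x))\,dx.$$

The induction has parameters $N$, $K$ and $\sigma_0$, chosen in that order. In Sections \ref{inductive} to \ref{section_flow}, the constant $C_0$ depends only on $d$ and $\theta$, the constant $C$ may also depend on $N$, and $C_K$ may also depend on $K$. None of them depends on $\sigma_0$, on the step of the induction or on the environment. The symbols $O$ and $O_K$ correspond to $C$ and $C_K$. Constants $C_p$ may depend on $p$ and on all the parameters.

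\subsection{The Random Environment}

The coefficients are defined on a probability space $(\Omega,\mathcal F,\PP)$ with a measure-preserving group $\{\tau_x\}_{x\in\R^d}$. They are jointly measurable, $A$ is symmetric, and
\begin{equation}\label{stationary}
(A,b)(x+y,\omega)=(A,b)(x,\tau_y\omega).
\end{equation}
For a constant $\Lambda\geq1$ and every $\omega$,
\begin{equation}\label{regular}
A\;\textrm{and}\;b\;\textrm{are bounded by}\;\Lambda\;\textrm{and}\;\Lambda\textrm{-Lipschitz, and}\;A\geq\Lambda^{-1}I.
\end{equation}
After a change of the unit of length, the finite range of dependence reads
\begin{equation}\label{range}
\textrm{the restrictions of}\;(A,b)\;\textrm{to sets at distance at least}\;1\;\textrm{are independent.}
\end{equation}
As in \cite{SZ}, isotropy means that, for every signed permutation matrix $r$,
\begin{equation}\label{isotropy}
\textrm{the fields}\;\;(A(r\,\cdot),b(r\,\cdot))\;\;\textrm{and}\;\;(rAr^t,rb)\;\;\textrm{have the same law.}
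\end{equation}
Finally, for a constant $\eta_0$ that will depend only on $d$ and $\Lambda$,
\begin{equation}\label{small}
\abs{A-I}\leq\eta_0\;\;\textrm{and}\;\;\abs b\leq\eta_0.
\end{equation}
The standing hypothesis is
\begin{equation}\label{steady}
(\ref{stationary}),\;(\ref{regular}),\;(\ref{range}),\;(\ref{isotropy})\;\textrm{and}\;(\ref{small}).
\end{equation}
The exterior ball condition on $U$ asks for an $r_0>0$ such that each point of $\partial U$ lies on a closed ball of radius $r_0$ that meets $\overline U$ at that point only.

\subsection{A Remark on Existence and Uniqueness}

A function is $L$-harmonic in an open set $O$ if it belongs to $C^2(O)\cap C(\overline O)$ and $Lu=0$ in $O$. Under (\ref{regular}) such functions obey the maximum principle and the interior Schauder estimates. The Dirichlet problem with continuous data is uniquely solvable in bounded domains with an exterior ball condition. See \cite[Theorems 3.1, 6.2 and 6.13]{GT}. The law $P_{x,\omega}$ of the diffusion is well defined and strongly Markov \cite{SV}, and It\^o's formula gives the usual representation of solutions. Suprema over $L$-harmonic functions in a ball can be taken over a countable dense set of boundary data, and are therefore measurable.

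\section{The Inductive Framework and Probabilistic Statement}\label{inductive}

For $r>0$ and $x\in\R^d$, define
$$\delta_r(x)=\sup_u\inf_h\norm{u-h}_{L^\infty(B_r(x))},$$
where $u$ is $L$-harmonic in $B_{2r}(x)$ with oscillation at most one, and $h$ is harmonic in $B_r(x)$. The field $\delta_r$ is stationary and takes values in $[0,1]$, and $\delta_r(x)$ is determined by the coefficients in $B_{2r}(x)$. Let $\phi$ be a smooth radial probability density supported in $B_{r/4}$. The mean value property gives, for $\abs{y-x}\leq r/2$ and $u$ that is $L$-harmonic in $B_{2r}(x)$,
\begin{equation}\label{mvp}
\abs{u-\phi*u}(y)\leq2\delta_r(x)\osc_{B_{2r}(x)}u,\qquad\abs{\Delta\phi*u}(y)\leq\norm{\Delta\phi}_{L^1}\delta_r(x)\osc_{B_{2r}(x)}u.
\end{equation}

Fix a large ratio $K$. To work \emph{at level $n$} is to take $K^n$ as the unit of length, so that $L$ has coefficients $(A(K^nx),K^nb(K^nx))$ and $\delta_1$ is a rescaling of the original $\delta_{K^n}$. Conditions (\ref{stationary}), (\ref{range}) and (\ref{isotropy}) hold at every level. Define
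$$\phi_0=\zeta\;\;\textrm{and}\;\;\phi_{n+1}=\zeta*\big(K^d\phi_n(K\,\cdot)\big).$$
These are radial probability densities supported in $B_{1/50}$, with $\norm{\Delta\phi_n}_{L^1}\leq C_0$.

A \emph{local kernel} is a bounded measurable function $F(x,y,\omega)$, continuous in $y$, with three properties.
\begin{itemize}
\item[(i)] $F(x,y)=0$ for $\abs{x-y}\geq1$, and $\int F(x,y)\,dy=0$.
\item[(ii)] The row $F(x,\cdot)$ is determined by the coefficients in $B_1(x)$.
\item[(iii)] The map from the coefficients to $F$ commutes with translations and signed permutations.
\end{itemize}
Rows indexed by two sets at distance at least $3$ are independent, and the law of $F$ is invariant under translations and signed permutations. Write $Fv(x)=\int F(x,y)v(y)\,dy$ and
$$\abs F(x)=\sup_y\abs{F(x,y)},\qquad\norm F_p=\norm{\abs F(0)}_p,\qquad\overline F=\E F,\qquad F^\circ=F-\overline F.$$
The drift of $F$ is $\beta(x)=\int F(x,y)(y-x)\,dy$. By symmetry it is centered, and
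$$\langle\beta_i,\beta_j\rangle=V(F)\,1_{i=j}$$
for a number $V(F)\geq0$. The induction also follows
$$m(F)=\frac12\int\overline F(0,y)y_1^2\,dy\qquad\textrm{and}\qquad\kappa(F)=\sup_{x_i,y_i}\Big\lvert\E\prod_{i=1}^3F^\circ(x_i,y_i)\Big\rvert.$$
At level $n$, the \emph{residual} of $F$ in radius $a$ is
$$e_a[F](x)=\sup\left\{\,\abs{\Delta v+Fv}(x)\;\middle|\;v=\phi_n*u,\;\;u\;\textrm{is $L$-harmonic in}\;B_a(x),\;\;\osc u\leq1\,\right\}.$$
It is only used when the rows of $F$ are supported in $B_{a/2}(x)$. The radius is $a=2$ unless it is indicated.

Fix an even integer $s\geq2d/\theta$ and let $q=16s$. Given a small $\sigma_0>0$, define
\begin{equation}\label{sigma}
\sigma_{n+1}=\left\{\begin{array}{ll}\sigma_n\big(1-\frac{\log K}{8\pi}\sigma_n^2\big)^{1/2}&\textrm{if}\;\;d=2,\\ K^{-1/2}\sigma_n(1+\sigma_n^{1/2})&\textrm{if}\;\;d=3,\\ K^{-1+\theta}\sigma_n&\textrm{if}\;\;d\geq4.\end{array}\right.
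\end{equation}
If $K$ is large and $\sigma_0$ is small in terms of $K$, this sequence decreases and
\begin{equation}\label{ratio}
\sigma_{n+1}\geq K^{-1+\theta}\sigma_n\qquad\textrm{and}\qquad\sigma_{n+1}\geq\tfrac12K^{1-d/2}\sigma_n.
\end{equation}
Moreover $\sigma_n/\rho(K^n)$ stays between two positive constants. For $d=2$ this is because each step increases $\sigma_n^{-2}$ by an amount comparable to $\log K$. For $d=3$ it is because $\prod(1+\sigma_n^{1/2})\leq2$.

\begin{con}\label{control}
A local kernel $F$ at level $n$ satisfies this control if, with $\sigma=\sigma_n$,
$$\abs F\leq\sigma^{1/2},\qquad\norm F_q\leq N\sigma,\qquad\norm{e[F](0)}_s\leq\sigma^4,$$
$$V(F)\leq\sigma^2,\qquad\abs{\overline F}\leq\sigma^{3/2},\qquad\abs{m(F)}\leq N\sigma^2,$$
and, if $d=2$, also $\kappa(F)\leq\sigma^4(\log K)^{2/3}$.
\end{con}

The following theorem does not use (\ref{small}), and its constants do not depend on $\Lambda$.

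\begin{thm}\label{induction}
Assume (\ref{stationary})--(\ref{isotropy}). Let $N$ be large in terms of $d$ and $\theta$, let $K$ be large in terms of $N$, and let $\sigma_0$ be small in terms of $K$. Suppose that
\begin{equation}\label{start}
\norm{\delta_1(0)}_{2q}\leq N\sigma_0\;\;\textrm{and some kernel}\;F_0\;\textrm{satisfies Control \ref{control} at level}\;0.
\end{equation}
Then for every $n$ there is a kernel $F_n$ satisfying Control \ref{control} at level $n$. The numbers $V_n=V(F_n)$ satisfy
\begin{equation}\label{flow}
\begin{array}{ll}\big\lvert V_{n+1}-V_n+\frac{\log K}{4\pi}V_n^2\big\rvert\leq\frac{\log K}{64\pi}\sigma_n^4&\textrm{if}\;\;d=2,\\[4pt] \abs{V_{n+1}-K^{2-d}V_n}\leq C_K\sigma_n^3&\textrm{if}\;\;d\geq3.\end{array}
\end{equation}
Furthermore $\norm{\delta_{K^n}(0)}_{2q}\leq C_K\sigma_n$, and $\norm{\delta_r(0)}_p\leq C_p\rho(r)$ for all $r\geq1$ and $p<\infty$.
\end{thm}

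\begin{cor}\label{delta_rate}
Assume (\ref{steady}), with $\eta_0$ small in terms of $d$ and $\Lambda$. For every admissible $\theta$, all $r\geq1$ and all $p<\infty$,
$$\norm{\delta_r(0)}_p\leq C_p\rho(r).$$
\end{cor}

\begin{proof}
By (\ref{mvp}), the kernel $F_0=0$ has residual at most $C_0\delta_1$. Hence (\ref{start}) holds as soon as $\norm{\delta_1(0)}_{2q}\leq\sigma_0^5$. If $u$ is $L$-harmonic in $B_2$ with oscillation at most one, the Schauder estimates and (\ref{small}) bound $\abs{\Delta u}$ on $B_1$ by $\eta_0$ times a constant depending on $d$ and $\Lambda$. Subtracting a Newtonian potential gives the same bound for $\delta_1(0)$. Theorem \ref{induction} thus applies with $\theta=\frac12$ when $\eta_0$ is small.

Now let $d\geq4$ and $\theta<\frac12$. The case just proven provides a scale $r_1$ at which $\norm{\delta_{r_1}(0)}_{2q}\leq\sigma_0^5$, for the parameters $q$ and $\sigma_0$ belonging to $\theta$. Apply Theorem \ref{induction} again with $r_1$ as the unit of length.
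\end{proof}

\section{The Harmonic Approximation in the Presence of a Bad Ball}\label{section_heal}

The first proposition is deterministic and holds at any level $n$. Define
$$\delta^*=\max_{z\in\G\cap B_{2K}}\delta_1(z)\qquad\textrm{and}\qquad\Pi=\max\left\{\,\delta_1(z)\delta_1(z')\;\middle|\;z,z'\in\G\cap B_{2K},\;\abs{z-z'}\geq5\,\right\}.$$
The two factors in each product are independent.

\begin{prop}\label{heal}
Assume (\ref{regular}), and let $K$ be any real number that is large in terms of $d$. Then
\begin{equation}\label{heal_1}
\delta_K(0)\leq C_0\frac{\log K}K\delta^*+C_K\Pi^{1/2},
\end{equation}
and, for every local kernel $F$,
\begin{equation}\label{heal_2}
\delta_K(0)\leq C_0\frac{\log K}K\delta^*+C_K\Pi+C_K\big\lVert\,\abs F+e[F]\,\big\rVert_{L^s(B_K)}.
\end{equation}
The constant $C_K$ can be taken increasing in $K$.
\end{prop}

\begin{proof}
Let $u$ be $L$-harmonic in $B_{2K}$ with oscillation at most one, and let $v=\phi_n*u$. Let $z_*$ attain $\delta^*$, and let $\delta^{**}$ be the maximum of $\delta_1(z)$ over the $z\in\G\cap B_{2K}$ with $\abs{z-z_*}\geq5$. Then $(\delta^{**})^2\leq\delta^*\delta^{**}\leq\Pi$. By (\ref{mvp}), for $y\in B_{2K-3}$,
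\begin{equation}\label{heal_3}
\abs{u-v}(y)+\abs{\Delta v}(y)\leq\left\{\begin{array}{ll}C_0\delta^*\osc_{B_3(y)}u&\textrm{for all}\;y,\\ C_0\delta^{**}&\textrm{if}\;\;y\notin B_6(z_*).\end{array}\right.
\end{equation}
The first goal is a harmonic function $h$ with
\begin{equation}\label{heal_4}
\abs{u-h}\leq C_0\frac{\log K}K\delta^*+C_K\delta^{**}\;\;\textrm{on}\;\;B_{3K/2}.
\end{equation}
If $\abs{z_*}>8K/5$, it suffices to subtract from $v$ the potential of $-\Delta v$ restricted to $B_{3K/2}$.

Otherwise let $B=B_{9K/5}$ and $o=\osc_{B_9(z_*)}u$, and define
$$h=v-\Phi*(-\Delta v\,1_B)\qquad\textrm{and}\qquad P=\Phi*(-\Delta v\,1_{B_6(z_*)}).$$
Then $h$ is harmonic in $B$, and on $B$
\begin{equation}\label{heal_5}
\abs{v-h-P}\leq C_K\delta^{**}\qquad\textrm{and}\qquad\abs P\leq C_0\delta^*o\log K.
\end{equation}
In particular $\osc_Bh\leq1+C_0o\log K+C_K\delta^{**}$.

Let $12\leq t\leq K/10$. On the sphere $\partial B_t(z_*)$, the potential $P$ differs from a multiple of $\Phi(\cdot-z_*)$ by at most $C_0ot^{1-d}$, and $\Phi(\cdot-z_*)$ is constant there. Since $d\geq2$, the maximum principle for $u$ and the gradient estimate for $h$ give
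$$o\leq\osc_{\partial B_t(z_*)}u\leq\frac{C_0t}K(1+o\log K)+\frac{C_0o}t+C_K\delta^{**}.$$
Fix $t$ large in terms of $d$, and then take $K$ large. The terms containing $o$ are absorbed, and $o\leq C_0/K+C_K\delta^{**}$. With (\ref{heal_3}) and (\ref{heal_5}) this proves (\ref{heal_4}), and therefore (\ref{heal_1}).

By (\ref{heal_4}) and the gradient estimate for $h$, every $y\in B_K$ satisfies $\osc_{B_3(y)}u\leq C_0K^{-1}\log K+C_K\delta^{**}$. Hence (\ref{heal_3}) gives
$$\abs{u-v}\leq C_0\frac{\log K}K\delta^*+C_K\Pi\;\;\textrm{on}\;\;B_K.$$
On the other hand, $\abs{\Delta v}\leq C_0\abs F+e[F]$ on $B_K$. Since $s>d/2$, the potential of $\Delta v\,1_{B_K}$ is bounded on $B_K$ by the last term of (\ref{heal_2}). Removing this potential from $v$ leaves a harmonic function, which proves (\ref{heal_2}).
\end{proof}

\begin{prop}\label{moments}
In the setting of Theorem \ref{induction}, suppose that kernels satisfying Control \ref{control} exist at the levels $0,\ldots,n$. Then
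$$\norm{\delta_{K^j}(0)}_{2q}\leq C_K\sigma_j\;\;\textrm{for all}\;\;j\leq n+1.$$
If they exist at every level, then $\norm{\delta_r(0)}_p\leq C_p\rho(r)$ for all $r\geq1$ and $p<\infty$.
\end{prop}

\begin{proof}
At any level, stationarity and independence give
$$\norm{\delta^*}_p\leq C_0K^{d/p}\norm{\delta_1(0)}_p\qquad\textrm{and}\qquad\norm{\Pi^{1/2}}_{2p}^2=\norm\Pi_p\leq C_K\norm{\delta_1(0)}_p^2.$$
Write $a_j(p)=\norm{\delta_{K^j}(0)}_p/\sigma_j$. For $p\geq s$ and $K$ large, $C_0K^{d/p-1}\log K\leq\frac12K^{-1+\theta}$. Proposition \ref{heal} and (\ref{ratio}) therefore imply, for $j\leq n$ and $p\geq s$,
$$a_{j+1}(s)\leq\tfrac12a_j(s)+C_K\sigma_ja_j(s)^2+C_K\qquad\textrm{and}\qquad a_{j+1}(2p)\leq\tfrac12a_j(2p)+C_Ka_j(p).$$
Recall that $a_0(2q)\leq N$. If $\sigma_0$ is small, the first inequality gives $a_j(s)\leq N+4C_K$ by induction on $j$. Five applications of the second then bound $a_j(32s)=a_j(2q)$ by a constant $C_K$.

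If the control holds at every level, further applications bound $\sup_ja_j(p)$ for each $p$, because $a_0(p)\leq1/\sigma_0$. For $K^{j+1}\leq r<K^{j+2}$, use (\ref{heal_1}) at level $j$ with ratio $r/K^j$. For $r<K$, use $\delta_r\leq1$.
\end{proof}

\section{The Kernel at the Next Scale}\label{section_kernel}

In this section and the next, the hypotheses of Theorem \ref{induction} are in force and Control \ref{control} holds at the levels $0,\ldots,n$. Write $F=F_n$, $\sigma=\sigma_n$ and $\sigma'=\sigma_{n+1}$. Since $\sigma\leq K\sigma'$ and $\sigma_0$ is small, $C_K\sigma^a\leq(\sigma')^b$ for each pair of exponents $a>b$ that occurs below.

Define the truncated Green's function
$$\Gamma=\Phi-\Phi*\zeta_K*\zeta_K.$$
It is radial, and by the mean value property it is supported in $B_{K/50}$. Uniformly in $K$, $\abs{D\Gamma(z)}\leq C_0\abs z^{1-d}$ and $\abs{D^2\Gamma(z)}\leq C_0\abs z^{-d}$. Every $C^2$ function satisfies
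\begin{equation}\label{split}
v=\zeta_K\zeta_Kv+\Gamma(-\Delta v).
\end{equation}
Let $k(x,y)$ be the kernel of $F^\circ\Gamma$. It is centered and determined by row $x$ of $F$, and it vanishes for $\abs{x-y}\geq K$. Because $F^\circ$ annihilates constants,
\begin{equation}\label{k}
\abs{k(x,y)}\leq C_0\abs{F^\circ}(x)(1+\abs{x-y})^{1-d}\qquad\textrm{and}\qquad\int k(x,y)\,dy=0.
\end{equation}
Likewise the kernel of $F\Gamma$ is bounded by $C_0\abs F(x)$. Products of such operators will be estimated by H\"older's inequality, at the cost of a constant $C_K$.

An operator $G$ at level $n$ determines the kernel at level $n+1$
\begin{equation}\label{bracket}
[G](x,y)=K^{d+2}(\zeta_KG\zeta_K)(Kx,Ky)=K^{2-d}\int\zeta(x-z/K)\,\big(G\,\zeta(\cdot/K-y)\big)(z)\,dz.
\end{equation}
Define
$$T=F+F\Gamma F+F\Gamma F\Gamma F\qquad\textrm{and}\qquad F^\flat=[T].$$
For $K$ large, $F^\flat$ is a local kernel whose row at $x$ is supported in $B_{1/10}(x)$ and determined by the coefficients there. It satisfies $\abs{F^\flat}\leq C_K$ and $\norm{F^\flat}_q\leq C_K\sigma$.

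The kernel $F^\flat$ needs three adjustments. The multiple of the Laplacian in its mean must be removed, its residual must be reduced, and its large rows must be discarded.

\begin{prop}\label{kernel}
There is a number $\lambda$ with $\abs\lambda\leq C\sigma^2$ such that
$$F^\natural=F^\flat-\lambda(\Delta\zeta+\zeta F^\flat)\;\;\textrm{satisfies}\;\;m(F^\natural)=0.$$
There is a local kernel $F'$ at level $n+1$ with $\abs{F'}\leq(\sigma')^{1/2}$ and $\norm{e[F'](0)}_s\leq(\sigma')^4$, and such that
\begin{equation}\label{kernel_0}
\norm{F'-F^\natural}_s\leq C_K\sigma^4\qquad\textrm{and}\qquad\norm{F'}_q\leq C_0\norm{F^\flat}_q+C_K\sigma^{17/16}.
\end{equation}
\end{prop}

\begin{proof}
\emph{The Expansion:} At level $n$, let $u$ be $L$-harmonic in a ball of radius $K/10$, with oscillation at most one. Let $v=\phi_n*u$ and $v'=\zeta_Kv$. In the units of level $n+1$, the function $v'$ is $\phi_{n+1}*u$. Write $-\Delta v=Fv+\xi$, so that $\abs\xi\leq e[F]$. By (\ref{split}),
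$$-\Delta v=F\zeta_Kv'+\xi+F\Gamma(-\Delta v).$$
Substitute this identity into itself twice, replace the remaining $-\Delta v$ by $Fv+\xi$, and apply $\zeta_K$. At the center of the ball,
$$-\Delta v'-\zeta_KT\zeta_Kv'=\zeta_K\Big(\sum_{j=0}^3(F\Gamma)^j\xi+(F\Gamma)^3Fv\Big).$$
This computation only involves points within $7K/100+6\leq K/10$ of the center. Since $\abs F\leq1$ and $4s\leq q$,
\begin{equation}\label{kernel_1}
\norm{e_{1/10}[F^\flat](0)}_s\leq C_K\big(\norm{e[F](0)}_s+\norm F_{4s}^4\big)\leq C_K\sigma^4.
\end{equation}

\emph{The Normalization:} Convolution with $\zeta_K$ changes $y_1^2$ by a constant. The function $\E(Ty_1^2)$ is constant, by symmetry. Hence
$$m(F^\flat)=\tfrac12\E(Ty_1^2)(0)=m(F)+\tfrac12\int\E\big(k(0,y)(F^\circ y_1^2)(y)\big)\,dy+O_K(\sigma^3).$$
The integrand vanishes for $\abs y\geq3$, so (\ref{k}) gives $\abs{m(F^\flat)}\leq C\sigma^2$. Since $m(\Delta\zeta)=1$ and $m(\zeta F^\flat)=m(F^\flat)$, the choice $\lambda=m(F^\flat)/(1+m(F^\flat))$ gives $m(F^\natural)=0$.

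From now on work at level $n+1$, and let $e^\natural=e_{1/2}[F^\natural]$. The identity $\Delta+F^\natural=(I-\lambda\zeta)(\Delta+F^\flat)$ and (\ref{kernel_1}) give
\begin{equation}\label{kernel_2}
\norm{e^\natural(0)}_s\leq C_K\sigma^4.
\end{equation}
A second bound comes from estimating $\Delta v'$ and $F^\natural v'$ separately. Let $\hat\delta(x)$ be the average over $B_{K/100}(Kx)$ of the field $\delta_1$ of level $n$. By (\ref{mvp}) and Proposition \ref{moments},
\begin{equation}\label{kernel_3}
e^\natural\leq C_0\abs{F^\natural}+C_K\hat\delta\leq C_K\qquad\textrm{and}\qquad\norm{\hat\delta(0)}_{2q}\leq C_K\sigma.
\end{equation}

\emph{The Correction:} Fix $x$. Given continuous data on $\partial B_{1/2}(x)$, let $u$ be their $L$-harmonic extension and let $v'=\phi_{n+1}*u$. The number $(\Delta v'+F^\natural v')(x)$ is a linear functional of the data. It is represented by a signed measure $\mu_x$ on $\partial B_{1/2}(x)$, with total mass zero and total variation at most $2e^\natural(x)$. Define
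$$F^\sharp(x,y)=F^\natural(x,y)-\int\zeta(z-y)\,\mu_x(dz).$$
This is a local kernel, and $\abs{F^\sharp-F^\natural}\leq C_0e^\natural$. If $u$ is $L$-harmonic in $B_2(x)$, then
$$(\Delta v'+F^\sharp v')(x)=\int\big(u-\zeta*\phi_{n+1}*u\big)\,d\mu_x.$$
By (\ref{mvp}), therefore, $e[F^\sharp]\leq4e^\natural\delta_1$. Proposition \ref{moments} gives $\PP(\delta_1(0)>\sigma^{1/2})\leq C_K\sigma^{q/2}$, and $q/2s=8$. With (\ref{kernel_2}) and (\ref{kernel_3}) it follows that
\begin{equation}\label{kernel_4}
\norm{e[F^\sharp](0)}_s\leq4\sigma^{1/2}\norm{e^\natural(0)}_s+C_K\sigma^8\leq C_K\sigma^{9/2}.
\end{equation}

To bound $F^\sharp$ in $L^q$, use (\ref{kernel_3}) on the event $\{e^\natural>\sigma^2\}$, which has probability at most $C_K\sigma^{2s}$ by (\ref{kernel_2}). This gives
$$\abs{F^\sharp}\leq C_0\abs{F^\natural}+C_0\sigma^2+C_K\hat\delta\,1_{\{e^\natural>\sigma^2\}}.$$
By H\"older's inequality the last term has $L^q$ norm at most $C_K\sigma^{1+s/q}=C_K\sigma^{17/16}$. Hence
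\begin{equation}\label{kernel_5}
\norm{F^\sharp}_q\leq C_0\norm{F^\flat}_q+C_K\sigma^{17/16}\leq C_K\sigma.
\end{equation}

\emph{The Truncation:} Let $F'(x,\cdot)=F^\sharp(x,\cdot)$ if $\abs{F^\sharp}(x)\leq(\sigma')^{1/2}$, and let $F'(x,\cdot)=0$ otherwise. By (\ref{kernel_5}) the second case has probability at most $C_K\sigma^{q/2}$. In that case $e[F'](x)\leq C_0$ and $\abs{F^\sharp}(x)\leq C_K$. The truncation thus changes the kernel and its residual by at most $C_K\sigma^8$ in $L^s$. The claims follow from (\ref{kernel_2}), (\ref{kernel_4}) and (\ref{kernel_5}).
\end{proof}

\section{The Flow of the Disorder and Proof of Theorem \ref{induction}}\label{section_flow}

It remains to verify for $F'$ the other five bounds of Control \ref{control}. The following consequence of independence is used throughout. A joint cumulant of $j$ variables, each determined by one row of $F$, vanishes unless all the rows lie within distance $3j$ of one another. For four centered variables,
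\begin{equation}\label{wick}
\E(Y_1Y_2Y_3Y_4)=\E(Y_1Y_2)\E(Y_3Y_4)+\E(Y_1Y_3)\E(Y_2Y_4)+\E(Y_1Y_4)\E(Y_2Y_3)+c_4,
\end{equation}
where $c_4$ is their joint cumulant.

\begin{prop}\label{linear}
The kernel $F'$ satisfies $\norm{F'}_q\leq N\sigma'$, $\abs{\overline{F'}}\leq(\sigma')^{3/2}$ and $\abs{m(F')}\leq N(\sigma')^2$.
\end{prop}

\begin{proof}
The bounds $\abs F\leq\sigma^{1/2}$ and $\abs{\overline F}\leq\sigma^{3/2}$ give $\norm{F^\flat-[F^\circ]}_q\leq C_K\sigma^{3/2}$. Since $[F^\circ](0,\cdot)$ is supported in $B_1$,
$$\abs{[F^\circ]}(0)\leq\int_{B_1}\abs{\partial_{y_1}\cdots\partial_{y_d}[F^\circ](0,y)}\,dy.$$
In view of (\ref{bracket}), it is therefore enough to estimate
\begin{equation}\label{Z}
Z=K^{1-d}\int Y(z)\,dz,\qquad Y(z)=K\,g_1(z/K)\,\big(F^\circ g_2(\cdot/K)\big)(z),
\end{equation}
where $g_1$ and $g_2$ are translates of $\zeta$ or of a fixed derivative of $\zeta$. The variable $Y(z)$ is centered and determined by row $z$. By Taylor's formula,
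$$Y(z)=(g_1Dg_2)(z/K)\cdot\beta(z)+Y'(z),\qquad\abs{Y'(z)}\leq C_0K^{-1}\abs{F^\circ}(z).$$
Since $g_1Dg_2$ is Lipschitz and the covariance of $\beta$ is supported in $B_3$,
$$\E(Z^2)\leq C_0K^{2-d}\big(V(F)+N^2\sigma^2/K\big).$$
For $3\leq j\leq q$, the $j$th cumulant of $Z$ is at most $C_0K^d(K^{1-d}N\sigma)^j$ in absolute value. Its $j$th root is at most $C_0K^{1-d/2}K^{-1/3}N\sigma$. As $q$ is even, the expansion of $\E(Z^q)$ in cumulants gives
\begin{equation}\label{linear_1}
\norm{[F^\circ]}_q\leq C_0K^{1-d/2}(1+NK^{-1/3})\sigma.
\end{equation}
Take $K\geq N^3$. Then (\ref{ratio}) and (\ref{kernel_0}) give $\norm{F'}_q\leq C_0\sigma'+C_K\sigma^{17/16}$. This is at most $N\sigma'$ if $N\geq2C_0$, which is the only condition on $N$.

The function $\overline F(0,\cdot)$ is even in each coordinate and symmetric under permutations. For smooth $g$, Taylor's formula gives
$$\big(\overline Fg(\cdot/K)\big)(z)=K^{-2}m(F)\Delta g(z/K)+O(K^{-4}\abs{\overline F}\norm{D^4g}_{L^\infty}).$$
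Hence
$$\abs{\overline{F'}}\leq\abs{[\overline F]}+C_K\sigma^2\leq CK^{-2}\sigma^{3/2}+C_K\sigma^2\leq K^{-3/2}\sigma^{3/2}\leq(\sigma')^{3/2}.$$
Finally, $m(F^\natural)=0$ and (\ref{kernel_0}) give $\abs{m(F')}\leq C_K\sigma^4$.
\end{proof}

In the plane, the third moments of $F$ enter the recursion for $V$. Their natural size $\sigma^3$ would hide the term of order $\sigma^4\log K$ in (\ref{intro_flow}). The next proposition shows that they stay below that term.

\begin{prop}\label{third}
If $d=2$, then $\kappa(F')\leq(\sigma')^4(\log K)^{2/3}$.
\end{prop}

\begin{proof}
By (\ref{kernel_0}) and the bounds on $\lambda$ and $\overline F$, in the norm $\norm\cdot_s$,
$$(F')^\circ=[F^\circ]+[F^\circ\Gamma F^\circ]^\circ+O_K(\sigma^{5/2}).$$
The first term is $O(\sigma)$ by (\ref{linear_1}), and the second is $O_K(\sigma^2)$. Therefore
\begin{equation}\label{third_1}
\kappa(F')\leq\kappa([F^\circ])+C\sigma^2\sup_{x,y}\norm{[F^\circ\Gamma F^\circ]^\circ(x,y)}_2+C_K\sigma^{9/2}.
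\end{equation}
Each value of $[F^\circ]$ has the form (\ref{Z}). The expectation of a product of three of the variables $Y$ is at most $C\kappa(F)$, and it vanishes unless the three points are within distance $6$. Hence $\kappa([F^\circ])\leq CK^{-3}K^2\kappa(F)$.

Each value of $[F^\circ\Gamma F^\circ]$ has the form
$$K^{-1}\iint g_1(z/K)\,k(z,z')\,w(z')\,dz\,dz',\qquad w=KF^\circ g_2(\cdot/K),\qquad\abs w\leq C\abs{F^\circ}.$$
Apply (\ref{wick}) to the covariance of $k(z,z')w(z')$ and $k(\tilde z,\tilde z')w(\tilde z')$. Two pairings remain. They require $(\tilde z,\tilde z')$ to be within a bounded distance of $(z,z')$ or of $(z',z)$, and by (\ref{k}) each is at most $C\sigma^4(1+\abs{z-z'})^{-2}$. The cumulant is $O(\sigma^4)$ and requires all four points to be close. The variance is therefore at most $C\sigma^4\log K$.

Now (\ref{third_1}) reads
$$\kappa(F')\leq\sigma^4\big(CK^{-1}(\log K)^{2/3}+C(\log K)^{1/2}+C_K\sigma^{1/2}\big).$$
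Since $\sigma'\geq\sigma/2$, the claim follows for $K$ large and $\sigma_0$ small.
\end{proof}

\begin{prop}\label{variance}
The numbers $V=V(F)$ and $V'=V(F')$ satisfy (\ref{flow}), and $V'\leq(\sigma')^2$.
\end{prop}

\begin{proof}
Let $Q=Ty_1=\beta_1+F\Gamma\beta_1+F\Gamma F\Gamma\beta_1$. The first component of the drift of $F^\flat$ is $K(\zeta_K*Q)(K\,\cdot)$. The drift of $F^\natural$ is obtained from that of $F^\flat$ by applying $I-\lambda\zeta$. Convolving a field with a compactly supported function multiplies its brackets $\langle\cdot,\cdot\rangle$ by the integral of that function. So, by (\ref{kernel_0}),
\begin{equation}\label{variance_1}
V'=(1-\lambda)^2K^{2-d}\langle Q,Q\rangle+O_K(\sigma^5).
\end{equation}
Since $\norm{Q(0)-\beta_1(0)}_2\leq C_K\sigma^2$, this proves (\ref{flow}) for $d\geq3$. The bound $V'\leq(\sigma')^2$ then follows from (\ref{sigma}).

Let $d=2$, and define
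$$Q_2(x)=\int k(x,y)\beta_1(y)\,dy,\qquad Q_3(x)=\iint k(x,y)k(y,z)\beta_1(z)\,dy\,dz.$$
Then $Q=\beta_1+Q_2+Q_3+\overline F\Gamma\beta_1+O_K(\sigma^{7/2})$ in $L^2(\Omega)$. The operator $\overline F\Gamma$ is convolution with a function of integral zero, so the term $\overline F\Gamma\beta_1$ drops out of every bracket. Therefore
\begin{equation}\label{variance_2}
\langle Q,Q\rangle=V+2\langle Q_2,\beta_1\rangle+\langle Q_2,Q_2\rangle+2\langle Q_3,\beta_1\rangle+O_K(\sigma^{9/2}).
\end{equation}
The bracket $\langle Q_2,\beta_1\rangle$ is the integral of $\E(k(0,y)\beta_1(y)\beta_1(x))$. This vanishes unless $\abs x,\abs y\leq6$, and so
\begin{equation}\label{variance_3}
\abs{\langle Q_2,\beta_1\rangle}\leq C\kappa(F)\leq C\sigma^4(\log K)^{2/3}.
\end{equation}

Let $J(z)=D\Gamma(z)1_{\{\abs z\geq1\}}$. This function is odd, and $\abs{J(z)}\leq C(1+\abs z)^{-1}$. For $\abs{x-y-z}\leq6$, Taylor's formula gives
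\begin{equation}\label{variance_4}
k(x,y)=\beta(x)\cdot J(z)+O\big(\abs{F^\circ}(x)(1+\abs z)^{-2}\big).
\end{equation}
Since $\abs{D\Gamma-D\Phi}\leq C/K$ and $\Gamma$ is radial,
$$\mathcal I=\int\abs J^2=\frac{\log K}{2\pi}+O(1)\qquad\textrm{and}\qquad\int J_1^2=\frac{\mathcal I}2.$$
The two remaining brackets are computed with (\ref{wick}). In both, the cumulant contributes $O(\sigma^4)$. The error in (\ref{variance_4}) also contributes $O(\sigma^4)$, because $(1+\abs z)^{-3}$ is integrable.

The bracket $\langle Q_2,Q_2\rangle$ is the integral over $(y,x',y')$ of $\Cov(k(0,y)\beta_1(y),k(x',y')\beta_1(y'))$. It has two pairings.
\begin{itemize}
\item In $\E(k(0,y)k(x',y'))\,\E(\beta_1(y)\beta_1(y'))$, the point $x'$ is near $0$ and $y'$ is near $y$. Both kernels carry $J(-y)$. Integrating in $x'$ and $y'$ leaves $V^2\abs{J(y)}^2$, so the contribution is $V^2\mathcal I$.
\item In $\E(k(0,y)\beta_1(y'))\,\E(\beta_1(y)k(x',y'))$, the point $y'$ is near $0$ and $x'$ is near $y$. The kernels carry $J(-y)$ and $J(y)$. Integrating in $x'$ and $y'$ leaves $V^2J_1(-y)J_1(y)$, so the contribution is $-V^2\mathcal I/2$.
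\end{itemize}
The bracket $\langle Q_3,\beta_1\rangle$ is the integral over $(y,z,x)$ of $\E(k(0,y)k(y,z)\beta_1(z)\beta_1(x))$. It has three pairings.
\begin{itemize}
\item In $\E(k(0,y)k(y,z))\,\E(\beta_1(z)\beta_1(x))$, the integral in $x$ gives the constant $V$. The integral in $z$ then vanishes by (\ref{k}).
\item In $\E(k(0,y)\beta_1(x))\,\E(k(y,z)\beta_1(z))$, the integral in $z$ gives $\E Q_2(y)$. This vanishes by stationarity and reflection of the first coordinate.
\item In $\E(k(0,y)\beta_1(z))\,\E(k(y,z)\beta_1(x))$, the point $z$ is near $0$ and $x$ is near $y$. Integrating in $z$ and $x$ leaves $V^2J_1(-y)J_1(y)$, so the contribution is $-V^2\mathcal I/2$.
\end{itemize}
Altogether,
$$\langle Q_2,Q_2\rangle+2\langle Q_3,\beta_1\rangle=\big(1-\tfrac12-1\big)V^2\mathcal I+O(\sigma^4)=-\frac{\log K}{4\pi}V^2+O(\sigma^4).$$
With (\ref{variance_1}), (\ref{variance_2}), (\ref{variance_3}) and $\abs\lambda\leq C\sigma^2$, this gives
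$$V'=V-\frac{\log K}{4\pi}V^2+O\big(\sigma^4(\log K)^{2/3}\big)+O_K(\sigma^{9/2}),$$
which implies (\ref{flow}) for $K$ large and $\sigma_0$ small. The map $t\mapsto t-\frac{\log K}{4\pi}t^2$ is increasing on $[0,\sigma^2]$. Hence $V'\leq\sigma^2-\frac{\log K}{8\pi}\sigma^4=(\sigma')^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{induction}]
Suppose that Control \ref{control} holds at the levels $0,\ldots,n$. By Propositions \ref{kernel}, \ref{linear}, \ref{third} and \ref{variance}, the kernel $F_{n+1}=F'$ satisfies it at level $n+1$, and (\ref{flow}) holds. The conditions imposed on $N$, $K$ and $\sigma_0$ do not depend on $n$. The estimates for $\delta_r$ are Proposition \ref{moments}.
\end{proof}

\section{Estimates for the Probability of Hitting a Ball}\label{section_hit}

The field $\delta_r$ gives interior information only. At the boundary one also needs to know that the diffusion can reach a nearby ball. Let $c_*=\frac12(20^{-d}-38^{-d})$, and let $H_r(y)$ be the event that
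$$P_{x,\omega}\big(X\;\textrm{hits}\;\overline B_r(y)\;\textrm{before leaving}\;B_{20r}(y)\big)\geq c_*\;\;\textrm{for all}\;\;x\in B_{10r}(y).$$
It is determined by the coefficients in $B_{20r}(y)$.

In this section $K$ and $\sigma_n$ are the parameters used for $\theta=\frac12$ in Corollary \ref{delta_rate}. At the price of decreasing $\eta_0$, the ratio $K$ may be taken larger and then $\sigma_0$ smaller.

\begin{prop}\label{hit}
Assume (\ref{steady}), with $\eta_0$ small in terms of $d$ and $\Lambda$. For every admissible $\theta$, all $n\geq0$ and all $p<\infty$,
$$\PP(\Omega\setminus H_{K^n}(0))\leq C_p\rho(K^n)^p.$$
\end{prop}

\begin{proof}
Write $\pi_n$ for the probability in question. For $\eta_0$ small, $L\abs x^{-d}>0$ on $B_{20}\setminus B_1$. Comparison with $\abs x^{-d}-20^{-d}$ shows that $\pi_0=0$.

Work at level $n$, and call $y\in\G\cap B_{20K}$ bad if $H_1(y)$ fails. Suppose that no two bad points are at distance $41$ or more, and that $\delta_1\leq K^{-3}$ on $\G\cap B_{20K}$. It will be shown that $H_K(0)$ then holds.

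Choose $a\in\{K/2,K\}$ so that no bad point is within distance $3$ of $\partial B_a$. Let $w(x)$ be the probability of leaving $B_{20K}$ before hitting $\overline B_a$, and let $M=\sup_{B_{a+4}}w$. Let $\psi$ be harmonic in $B_{19K}\setminus\overline B_{a+3}$, equal to $0$ on the inner sphere and to $1$ on the outer sphere. On this annulus (\ref{mvp}) gives $\abs{w-\zeta*w}+\abs{\Delta\zeta*w}\leq C_0K^{-3}$. By the maximum principle,
\begin{equation}\label{hit_1}
w\leq M+\psi+C_0/K\;\;\textrm{on}\;\;B_{19K}\setminus B_{a+3}.
\end{equation}
In particular $w\leq M+C_0/K$ on $\overline B_{a+20}$.

If $a\leq\abs x\leq a+4$, there is a grid point $y$ that is not bad, with $\overline B_1(y)\subset B_a$ and $\abs{x-y}<10$. The strong Markov property gives $w(x)\leq(1-c_*)(M+C_0/K)$. Hence $M\leq C_0/K$. Comparison with the subharmonic function $(K/2)^d(\abs x^{-d}-(19K)^{-d})$ shows that $\psi\leq1-2c_*$ for $\abs x\leq10K$. For $K$ large, (\ref{hit_1}) now gives $w\leq1-c_*$ on $B_{10K}$, and so $H_K(0)$ holds.

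Points at distance at least $41$ are bad independently. Therefore
$$\pi_{n+1}\leq C_K\pi_n^2+C_K\PP(\delta_{K^n}(0)>K^{-3}).$$
By Theorem \ref{induction}, the last term is at most $C_K\sigma_n$, and also at most $C_p\sigma_n^p$ for every $p$. If $\sigma_0$ is small, the first bound and $\pi_0=0$ give $\pi_n\leq C_K\sigma_n$ by induction. Thus $\pi_n\to0$, and for large $n$
$$\pi_{n+1}\leq\tfrac12K^{-p}\pi_n+C_p\sigma_n^p.$$
Since $\sigma_{n+1}\geq\sigma_n/K$, it follows that $\pi_n\leq C_p\sigma_n^p$ for every $p$. This is the claim, because $\sigma_n\leq C\rho(K^n)^{1/2}$ for every admissible $\theta$.
\end{proof}

\section{The Quantitative Estimate and Proof of Theorem \ref{main}}\label{section_rate}

Constants in this section may depend on $U$ and on all the parameters. The ratio $K$ is that of Proposition \ref{hit}. Fix $j\in\mathbb N$ and let $\alpha=\theta/4$. For $R=2^k$ with $k\geq1$, let $r_*$ be the largest power of $K$ not exceeding $R\rho(R)$. The sums below run over the scales $r=2^ir_*\leq jR$ with $i\geq0$. Define
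$$\delta_r^*=\max_{z\in r\G\cap B_{jR}}\delta_r(z),\qquad S_1=\sum_r\Big(\frac rR\Big)^{1-\alpha}\delta_r^*,\qquad S_2=\sum_r\Big(\frac rR\Big)^{-\alpha}\delta_r^*.$$
Let $\mathcal E$ be the event that $H_{r_*}(y)$ fails for some $y\in r_*\G\cap B_{10jR}$, and set
$$\mathcal Z_{j,k}=\frac{r_*}R+S_1+S_2^{2/\theta}+1_{\mathcal E}.$$

\begin{prop}\label{Zbound}
Assume (\ref{steady}), with $\eta_0$ small. For every $p<\infty$, $\norm{\mathcal Z_{j,k}}_p\leq C_p\rho(2^k)$.
\end{prop}

\begin{proof}
For $p\geq d/\alpha$, Corollary \ref{delta_rate} gives $\norm{\delta_r^*}_p\leq C_p(R/r)^\alpha\rho(r)$. In each of the three cases of (\ref{rho}), and for $r_*\leq r\leq jR$,
$$\rho(r)\leq C(R/r)^{1-\theta}\rho(R)\qquad\textrm{and}\qquad\rho(r)\leq\rho(r_*)\leq C\rho(R)^\theta.$$
Also $R/r_*\leq K/\rho(R)$. Therefore
$$\norm{S_1}_p\leq C_p\rho(R)\sum_r(r/R)^{\theta/2}\leq C_p\rho(R),\qquad\norm{S_2}_p\leq C_p(R/r_*)^{\theta/2}\rho(R)^\theta\leq C_p\rho(R)^{\theta/2}.$$
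By Proposition \ref{hit}, $\PP(\mathcal E)\leq C_p\rho(R)^{\theta p-d}$ for every $p$.
\end{proof}

\begin{prop}\label{dirichlet}
Assume (\ref{regular}), and let $U\subset B_j$ satisfy an exterior ball condition. If $2^{k-1}<1/\epsilon\leq2^k$ and $\overline u$ is Lipschitz on $\overline U$, then
$$\norm{u^\epsilon-\overline u}_{L^\infty(U)}\leq C\mathcal Z_{j,k}\Lip(\overline u).$$
\end{prop}

\begin{proof}
Assume $\Lip(\overline u)=1$. On $O=U/\epsilon\subset B_{jR}$ define
$$u=\epsilon^{-1}u^\epsilon(\epsilon\,\cdot),\qquad h=\epsilon^{-1}\overline u(\epsilon\,\cdot),\qquad w=u-h,\qquad W=\sup_O\abs w,\qquad t(x)=\dist(x,\partial O).$$
The function $h$ is $1$-Lipschitz, and the claim is that $W\leq CR\mathcal Z_{j,k}$. The maximum principle gives $W\leq2jR$. It may therefore be assumed that $\mathcal E$ does not occur, and that $k$ is so large that $2r_*\leq r_0/\epsilon$.

\emph{The Boundary Layer:} Let $x\in O$ with $t(x)\leq6r_*$. The exterior ball at a nearest boundary point contains a ball $\overline B_{r_*}(y)$ disjoint from $\overline O$, with $y\in r_*\G$ and $\abs{x-y}<9r_*$. Let $\tau$ be the exit time from $O\cap B_{20r_*}(y)$. Since $H_{r_*}(y)$ holds, $X_\tau\in\partial O$ with probability at least $c_*$. Writing $w(x)=E_{x,\omega}(w(X_\tau))+E_{x,\omega}(h(X_\tau)-h(x))$ gives
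\begin{equation}\label{dirichlet_1}
\abs{w(x)}\leq(1-c_*)W+40r_*.
\end{equation}

\emph{The Interior:} Let $t(x)>6r_*$, and choose $r=2^ir_*$ with $3r\leq t(x)<6r$. Apply (\ref{mvp}) about a point of $r\G$ within distance $r/2$ of $x$. Since $h=\zeta_r*h$ at $x$,
\begin{equation}\label{dirichlet_2}
\abs{w-\zeta_r*w}(x)\leq2\delta_r^*(4r+2W)\leq8(r/R)^\alpha(RS_1+WS_2).
\end{equation}
Let $g(t)=1-(1+t/r_0)^{1-d}$ and $\Psi=g(\epsilon t(\cdot))^\alpha$, so that $0\leq\Psi\leq1$. Let $x^*$ be the center of the exterior ball of radius $r_0/\epsilon$ at a boundary point nearest to $x$. Then
$$\Psi(y)\leq g(\epsilon\abs{y-x^*}-r_0)^\alpha\;\;\textrm{on}\;\;O,\;\;\textrm{with equality at}\;\;y=x.$$
The function $g(\epsilon\abs{y-x^*}-r_0)$ is superharmonic. On $B_r(x)$ it is comparable to $r/R$, and the length of its gradient is comparable to $1/R$. The Laplacian of its $\alpha$th power is therefore at most $-cr^{-2}(r/R)^\alpha$ there, and
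\begin{equation}\label{dirichlet_3}
(\zeta_r*\Psi)(x)\leq\Psi(x)-c(r/R)^\alpha.
\end{equation}

\emph{Conclusion:} Let $\Theta>8c^{-1}(RS_1+WS_2)$. By (\ref{dirichlet_2}) and (\ref{dirichlet_3}), at any point with $t(x)>6r_*$ each of the functions $\pm w-\Theta\Psi$ is strictly smaller than its average against $\zeta_r$. Their maxima over $\overline O$ are thus attained where $t\leq6r_*$. With (\ref{dirichlet_1}) this gives $W\leq(1-c_*)W+40r_*+\Theta$, and hence
$$W\leq C(r_*+RS_1+WS_2).$$
If $CS_2\leq\frac12$, the last term is absorbed. Otherwise $W\leq2jR\leq CRS_2^{2/\theta}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{rate}]
Choose $j$ with $U\subset B_j$, and let $\mathcal X_\epsilon=C\mathcal Z_{j,k}$ for $2^{k-1}<1/\epsilon\leq2^k$. Propositions \ref{Zbound} and \ref{dirichlet} give the moment bounds and (\ref{rate_lip}). By Chebyshev's inequality with $p$ large and the Borel--Cantelli lemma, almost surely, for every $j$ and every $\gamma>0$,
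\begin{equation}\label{as}
\mathcal Z_{j,k}\leq k^\gamma\rho(2^k)\;\;\textrm{for all large}\;\;k.
\end{equation}
This event does not depend on $U$ or on $f$.

Let $f\in C^2(\R^d)$. The barriers $g(\abs{x-x^*}-r_0)$ attached to the exterior balls of $U$ are uniformly strictly superharmonic on $U$. Hence $\abs{\overline u-f}\leq C\norm{D^2f}_{L^\infty(U)}\dist(\cdot,\partial U)$. Together with the interior gradient estimate, this shows that $\Lip(\overline u)\leq C(\norm{Df}_{L^\infty}+\norm{D^2f}_{L^\infty})$, the norms being taken over $B_j$.

If $f$ has modulus $\varpi_f$ and $0<t\leq1$, apply this bound to $\zeta_t*f$. The maximum principle gives
$$\norm{u^\epsilon-\overline u}_{L^\infty(U)}\leq2\varpi_f(t)+C\mathcal X_\epsilon t^{-2}\varpi_f(t).$$
The choice $t=\mathcal X_\epsilon^{1/2}$ proves (\ref{rate_mod}) when $\mathcal X_\epsilon\leq1$. When $\mathcal X_\epsilon>1$, it follows from $\osc_{\partial U}f\leq C\varpi_f(1)$.

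Finally, every $f\in C(\partial U)$ extends to a uniformly continuous function on $\R^d$. On the event (\ref{as}), $\mathcal X_\epsilon\to0$, as is seen by taking $\gamma<\frac12$. Theorem \ref{main} now follows from (\ref{rate_mod}).
\end{proof}

\section{The Optimality of the Rates}\label{section_sharp}

The lower bounds for $d\in\{2,3\}$ come from an environment for which $V_n$ remains comparable to $\sigma_n^2$. Let $\mathcal W_1,\ldots,\mathcal W_d$ be independent white noises, and define the vector field $b^0$ by
$$b^0_i=\zeta*\operatorname{sgn}(\zeta*\mathcal W_i).$$
It is stationary and isotropic, it is bounded together with its derivatives, and its range of dependence is less than one. Its law is invariant under $b^0\mapsto-b^0$. Signs of nonnegatively correlated Gaussian variables are nonnegatively correlated, so $\langle b_1^0,b_1^0\rangle>0$. For small $t>0$, the environment $A=I$, $b=tb^0$ satisfies (\ref{steady}).

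\begin{prop}\label{example}
Let $d\in\{2,3\}$. For all small $t$, Theorem \ref{induction} applies to this environment with kernels satisfying $V_n\geq c\sigma_n^2$ for all $n$, where $c>0$.
\end{prop}

\begin{proof}
In this proof, constants written $C$ or $O(\cdot)$ depend only on $d$. An $L$-harmonic function satisfies $-\Delta u=Gu$, where $G=2tb^0\cdot D$. Let $\Gamma_1=\Phi-\Phi*\zeta*\zeta$. Since $D\Gamma_1$ is integrable, $G\Gamma_1$ has norm at most $Ct$ on $L^\infty$. With $v=\zeta*u$, iterating (\ref{split}) for $K=1$ gives
$$-\Delta v=F_0v+\zeta(G\Gamma_1)^4Gu,\qquad\textrm{where}\qquad F_0=\zeta\sum_{i=0}^3(G\Gamma_1)^iG\zeta.$$
The kernel $F_0$ is local and $\abs{F_0}\leq Ct$. The interior gradient estimate gives $e[F_0]\leq Ct^5$ and $\delta_1\leq Ct$. The term $i=0$ is odd in $b^0$, so its first and third moments vanish. Hence
$$\abs{\overline{F_0}}+\abs{m(F_0)}\leq Ct^2,\qquad\kappa(F_0)\leq Ct^4,\qquad V_0=4t^2\langle b_1^0,b_1^0\rangle+O(t^3).$$
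Set $\sigma_0^2=2V_0$, so that $\sigma_0$ is comparable to $t$. Then (\ref{start}) holds if $N$ is large, $K$ is large in terms of $N$, and $t$ is small in terms of $K$.

If $d=2$ and $V_n\geq\sigma_n^2/4$, then (\ref{flow}) gives
$$V_{n+1}\geq\frac{\sigma_n^2}4-\frac{\log K}{64\pi}\sigma_n^4-\frac{\log K}{64\pi}\sigma_n^4=\frac{\sigma_{n+1}^2}4.$$
If $d=3$, then $\sigma_n\leq2K^{-n/2}\sigma_0$, and summing (\ref{flow}) gives $K^nV_n\geq V_0-C_K\sigma_0^3\geq\sigma_0^2/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Here $\overline u=x_1$. Let $d\in\{2,3\}$ and take the environment of Proposition \ref{example}. Choose $n$ with $3K^n\leq1/\epsilon<3K^{n+1}$. At level $n$, the function $u=(\epsilon K^n)^{-1}u^\epsilon(\epsilon K^n\,\cdot)$ is $L$-harmonic in $B_2$, and
$$u=x_1+w\qquad\textrm{with}\qquad\abs w\leq W=3K\norm{u^\epsilon-\overline u}_{L^\infty(U)}.$$
For $v=\phi_n*u$ and the drift $\beta$ of $F_n$,
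$$\Delta v+F_nv=\beta_1+(\Delta+F_n)(\phi_n*w).$$
At the origin, the left side is at most $e[F_n](0)(4+2W)$ in absolute value. Since $\abs{F_n}$ and $e[F_n]$ are bounded, $\abs{\beta_1(0)}\leq C(W+e[F_n](0))$. The finite range of $\beta$ now gives
$$c\sigma_n\leq V_n^{1/2}\leq C\norm{\beta_1(0)}_2\leq C\norm W_2+C\sigma_n^4.$$
For small $\epsilon$ the last term is absorbed, and $\sigma_n$ is comparable to $\rho(1/\epsilon)$.

For the second statement, suppose that $b$ does not vanish identically. By stationarity, isotropy and continuity, there is $a\in(0,1)$ such that $b_1\geq a$ on $B_a$ with positive probability. The function $w=\epsilon^{-1}(u^\epsilon-\overline u)(\epsilon\,\cdot)$ satisfies $Lw=-b_1$ in $B_1$. If $\tau$ is the exit time from $B_a$, then on that event
$$2\sup\abs w\geq w(0)-E_{0,\omega}(w(X_\tau))\geq aE_{0,\omega}(\tau)\geq ca^3.$$
The last inequality is It\^o's formula for $\abs x^2$, since the coefficients are bounded.
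\end{proof}

\end{document}
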